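\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\co{\colon\thinspace}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\tb}{{\tt tb}}
\newcommand{\eps}{\varepsilon}
\newcommand{\xist}{\xi_{\mathrm{st}}}
\newcommand{\rc}{r_{\mathrm{c}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Contact homeomorphisms of $3$-manifolds]{Contact homeomorphisms of
$3$-manifolds:\\ smoothing and homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By theorems of Moise, Munkres, Cerf and Hatcher, the topological and the smooth category agree in dimension three. We prove the same for contact manifolds. Every topological contact $3$-manifold has a smoothing, unique up to contactomorphism. A homeomorphism that is locally a uniform limit of contact embeddings can be approximated by global contactomorphisms, and such maps are recognised by their effect on neighbourhoods of small Legendrian unknots. For every closed contact $3$-manifold, the contactomorphism group with its $C^\infty$-topology is weakly homotopy equivalent to the group of contact homeomorphisms, and its identity component is $C^0$-closed. Applications include a theorem on removable singularities, the topological invariance of Legendrian isotopy classes, and the simplicity of the identity component of the group of contact homeomorphisms.
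\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism $f\co M\to M'$ between contact manifolds is called a \emph{contact homeomorphism} if every point of $M$ has a neighbourhood $U$ on which $f$ is a uniform limit of contact embeddings $U\to M'$. A \emph{topological contact manifold} is a topological manifold with an atlas of charts into standard contact space whose transition maps are contact homeomorphisms. These notions rest on the contact version of Eliashberg--Gromov rigidity: a diffeomorphism that is a contact homeomorphism preserves the contact structure, see~\cite{musp14}.

For $3$-manifolds without further structure, the passage from diffeomorphisms to homeomorphisms is well understood. Smooth structures exist and are unique, by Moise~\cite{mois52} and Munkres~\cite{munk60}. The groups of diffeomorphisms and of homeomorphisms have the same weak homotopy type, by Cerf~\cite{cerf59} and Hatcher~\cite{hatc83}. This is why Ding and Geiges~\cite{dige10} could recover Gluck's computation~\cite{gluc62} of the homeotopy group of $S^1\times S^2$ by working with contactomorphisms. Their argument also shows that the coorientation-preserving contact mapping classes which act trivially on homology form an infinite cyclic group. Contactomorphism groups of many other $3$-manifolds have since been studied, for instance in \cite{gima17,elmi21,fmp20,femu22}. These results concern the $C^\infty$-topology, and their basic tool, Gray stability, needs control of derivatives.

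Less is known about contact homeomorphisms. M\"uller~\cite{mull19} characterised contact embeddings among smooth ones by a $C^0$-invariant. Dimitroglou Rizell and Sullivan~\cite{drsu24} used Bennequin's inequality to show that, in dimension three, a smooth image of a Legendrian knot is Legendrian and contactomorphic to the original knot. Serraille and Stoki\'c~\cite{sest25} proved that characteristic foliations of surfaces with smooth image are preserved. To our knowledge, it has remained open whether a contact homeomorphism in the above local sense can map a tight manifold onto an overtwisted one. The same goes for the question whether a $C^0$-small contactomorphism of an arbitrary closed $3$-manifold is contact isotopic to the identity.

We answer these questions by proving the contact analogues of the theorems of Moise--Munkres and Cerf--Hatcher. The central step is a stability theorem whose hypotheses involve no derivatives: a locally tight contact structure is determined, up to a small diffeomorphism, by knowing that certain small solid tori have a Legendrian core with $\tb=-1$. Comparing contact structures along a fine Legendrian skeleton is an idea of Colin, Giroux and Honda \cite{coli99,giro02,cgh09}. What we add is a way to recover the twisting along each edge of the skeleton from closed curves. The other ingredients are Eliashberg's classification of tight contact structures on the ball and, for the statement about homotopy types only, its parametric version due to Eliashberg and Mishachev~\cite{elmi21}.

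The results are stated in the next section. The stability theorem occupies Sections \ref{section:scaffold} and~\ref{section:stability}. In Sections \ref{section:approx} and~\ref{section:smoothing} we deduce the approximation and smoothing theorems, and in Section~\ref{section:group} we compare the two transformation groups. Section~\ref{section:appl} contains applications.

\section{Contact homeomorphisms of $3$-manifolds}

All contact manifolds are $3$-dimensional; our general reference is~\cite{geig08}. A contact structure is a plane field, not necessarily coorientable, and a contactomorphism is a diffeomorphism preserving the plane fields. A \emph{Darboux ball} is an open set contactomorphic to $(\R^3,\xist)$. Every point lies in arbitrarily small Darboux balls. Given a complete Riemannian metric, we write $\|h\|=\sup_x d(x,h(x))$, and $Z_\eps$ for the open $\eps$-neighbourhood of a set~$Z$.

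An \emph{open solid torus} is an open set $V$ homeomorphic to $S^1\times\R^2$. A \emph{core} of $V$ is the image of $S^1\times\{0\}$ under any such homeomorphism. Two smooth cores, taken without orientation, are related by a compactly supported smooth isotopy of~$V$. We call $V$ \emph{sharp} if one of its cores is a Legendrian unknot with $\tb=-1$, the largest value allowed by Bennequin's inequality~\cite{benn83}.

\begin{thm}
\label{thm:approx}
For a homeomorphism $f\co (M,\xi)\to(M',\xi')$ between contact $3$-manifolds without boundary, the following are equivalent.
\begin{itemize}
\item[(a)] $f$ is a contact homeomorphism.
\item[(b)] $f$ preserves the contact orientations, and every point of $M$ has a neighbourhood $U$ such that $f$ maps sharp solid tori in $U$ to sharp solid tori.
\item[(c)] For every continuous function $\eps\co M\to\R^+$ there is a contactomorphism $g\co M\to M'$ with $d(f(x),g(x))<\eps(x)$ for all~$x$.
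\end{itemize}
\end{thm}

By (c), compositions and inverses of contact homeomorphisms are contact homeomorphisms. So is any homeomorphism that is a locally uniform limit of them.

\begin{thm}
\label{thm:smoothing}
Every topological contact $3$-manifold admits a contact homeomorphism to a smooth contact manifold. The latter is unique up to contactomorphism.
\end{thm}

For closed $M$, write $\Cont(M,\xi)$ for the group of contactomorphisms with the $C^\infty$-topology, and $\Cont_0(M,\xi)$ for its identity component. Write $\Homeo(M,\xi)$ for the group of contact homeomorphisms with the topology of uniform convergence.

\begin{thm}
\label{thm:group}
For every closed contact $3$-manifold, the inclusion
\[ \Cont(M,\xi)\longrightarrow\Homeo(M,\xi) \]
is a weak homotopy equivalence. The subgroup $\Cont_0(M,\xi)$ is open and closed in $\Cont(M,\xi)$ for the $C^0$-topology.
\end{thm}

All three theorems will be derived from the following statement.

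\begin{prop}
\label{prop:stability}
Let $(M,\xi)$ be a contact $3$-manifold with a complete Riemannian metric, and let $\eps>0$. There is a locally finite family $\VV$ of sharp solid tori of diameter $<\eps$ with the following property. Suppose that $\xi'$ is a contact structure on $M$ which induces the same orientation as~$\xi$, is tight on every open set of diameter $<\eps$, and for which every $V\in\VV$ is sharp. Then there is a diffeomorphism $h$ of $M$ such that
\[ h^*\xi'=\xi,\qquad \|h\|<\eps, \]
and $h(x)=x$ whenever $\xi'=\xi$ on the $\eps$-ball about~$x$.
\end{prop}

In Colin's stability theorem~\cite{coli99} the two plane fields are assumed to be $C^0$-close. Here they need not be close at any point.

\section{Building a scaffold}
\label{section:scaffold}

We use convex surfaces only inside balls, where coorientations exist. A Legendrian circle on a surface $S$ is \emph{standard} if it is given by $x=y=0$ in coordinates $(\theta,x,y)\in\R/2\pi\Z\times\R^2$ in which
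\[ \xi=\ker(\cos\theta\,dx-\sin\theta\,dy) \]
and $S$ lies in $\{x=0\}$ or in $\{y=0\}$. A dividing set meets such a circle in two points. We shall need the following facts, for which see \cite{elia92,giro91} and \cite[Sections 3 and~4]{hond00}.

\begin{itemize}
\item[(C1)] A compact orientable surface $S$ with standard boundary can be made convex by a $C^\infty$-small isotopy fixed near~$\partial S$. Suppose $S$ is connected, has non-empty standard boundary, and is convex for two contact structures $\xi,\xi'$ that agree near~$\partial S$. If the dividing sets are isotopic rel boundary, then $h^*\xi'=\xi$ near $S$ for a diffeomorphism $h$ with compact support in any prescribed neighbourhood of $S\setminus\partial S$.
\item[(C2)] In a tight manifold, the dividing set of a convex sphere is connected. That of a convex disc with standard boundary is a single arc.
\item[(C3)] Two tight contact structures on a closed ball that agree near the boundary are related by a diffeomorphism supported in the interior.
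\item[(C4)] A tight solid torus whose convex boundary has two longitudinal dividing curves is a standard neighbourhood of a Legendrian core. The contact framing of that core is given by the dividing curves, and no Legendrian core has larger framing.
\end{itemize}

By (C4) and Bennequin's inequality, if such a solid torus lies unknotted in a tight ball, then its interior is sharp if and only if the dividing curves have framing~$-1$.

A \emph{scaffold} in $M$ is a $3$-dimensional submanifold $N$, closed as a subset, which is cut into balls by a locally finite family of disjoint discs. We call the balls \emph{blocks} and the discs \emph{gates}. Each block is either a \emph{joint}, with three gates, or a \emph{tube}, with two. Each gate lies between a joint and a tube, and the two ends of a tube lie on different joints. The boundary of a gate is its \emph{rim}. The intersection of a block with $\partial N$, a pair of pants or an annulus, is its \emph{side}.

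A contact structure is \emph{adapted} to $N$ if it is tight near each block, all sides and gates are convex, and each rim has standard coordinates in which $\partial N=\{y=0\}$ and the gate is $\{x=0,\ y\geq 0\}$.

\begin{lem}
\label{lem:blocks}
{\rm (a)} For an adapted contact structure, the dividing set on the side of a tube consists of two arcs joining the two rims. On the side of a joint it consists of three arcs, one for each pair of rims.

{\rm (b)} Let $W$ be a union of blocks. Suppose that $\xi,\xi'$ are adapted along~$W$, agree near the rims, and have dividing sets isotopic rel boundary on each side. Then $h^*\xi'=\xi$ near~$W$, where $h$ is a composition of three diffeomorphisms. These are supported, respectively, in arbitrarily small neighbourhoods of the open sides, in such neighbourhoods of the open gates, and in the open blocks.
\end{lem}

\begin{proof}
Round the edges of a block. By (C2), its dividing set is a single circle that crosses each gate once, which gives~(a). For (b), apply (C1) to the sides, then (C1) and (C2) to the gates, and finally (C3) to the blocks.
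\end{proof}

Consider a solid torus formed by a cyclic sequence of blocks, with edges rounded. By (a), its dividing set has two strands running along each block. Since a dividing set separates, it consists of two longitudes. So (C4) applies if the solid torus lies in a tight ball.

\begin{lem}
\label{lem:exist}
Given an open cover of $(M,\xi)$, there are a scaffold $N$ to which $\xi$ is adapted and a locally finite cell decomposition of $M$ such that:
\begin{itemize}
\item[(i)] each cell, and each tube together with its two joints, lies in a member of the cover;
\item[(ii)] the interior of each $2$-cell contains a convex disc $F$ with standard boundary, and the $2$-skeleton minus the interiors of these discs lies in $\Int N$.
\end{itemize}
\end{lem}

\begin{proof}
We use Giroux's contact cell decomposition~\cite{giro02}, see also \cite[Section~4]{etny06}. It is obtained from an arbitrarily fine triangulation by local modifications, so compactness and coorientability play no role. Its $1$-skeleton is a Legendrian graph, which we may take without loops and with all vertices of valence $d\geq3$. A thin standard neighbourhood $N$ of this graph is a union of contact $0$- and $1$-handles. Each $2$-cell meets the convex surface $\partial N$ in a curve $\beta$ that crosses the dividing set twice.

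Take the $1$-handles as tubes, with standard rims. A $0$-handle meets $\partial N$ in a sphere with $d$ holes, which are joined cyclically by $d$ dividing arcs. Cut this surface into pairs of pants and annuli along $d-3$ pairs of parallel circles, each crossing the dividing set twice. Make these circles standard by Legendrian realisation \cite[Section~3]{hond00}, and span them by disjoint convex discs in the $0$-handle. This gives the scaffold.

Each curve $\beta$ lies in a finite union of sides. This is a convex surface with standard boundary, and we take a parallel copy of it just inside~$N$. The copies belonging to different curves $\beta$ can be chosen disjoint. On each copy, realise the intersection with the corresponding $2$-cell as a Legendrian curve, by an ambient isotopy supported near that copy, and let these isotopies carry the cell decomposition along. The Legendrian curve has $\tb=-1$ and bounds a disc $F$ in its $2$-cell. A further small isotopy makes $F$ convex with standard boundary.
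\end{proof}

The next lemma provides the closed curves that will detect the twisting of a tube.

\begin{lem}
\label{lem:theta}
Let $W$ be the union of a tube $T$ and its two joints, with $\xi$ adapted, and suppose that $W$ lies in a Darboux ball~$B$. One can attach two further tubes $T',T''\subset B$ to the free gates of $W$, each running from one joint to the other, so that $\xi$ is adapted to the scaffold $H=W\cup T'\cup T''$ and the following holds. Each of the three solid tori obtained by omitting one tube from $H$ has sharp interior.
\end{lem}

\begin{proof}
We begin with a model. In the standard $S^3\subset\mathbb{C}^2$, the Legendrian arcs
\[ t\longmapsto(\cos t,\zeta\sin t),\qquad 0\leq t\leq\pi,\quad \zeta^3=1, \]
form a theta graph. Rotating one arc in the second coordinate deforms the union of any two of them, through piecewise smooth Legendrian knots, into a Legendrian great circle. After rounding corners, each of the three cycles is therefore an unknot with $\tb=-1$. So a standard neighbourhood $H^0$ of the graph is a scaffold with the required property. Let $W^0$ be the union of its two joints and one of its tubes.

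By Lemma~\ref{lem:blocks}(a), there is a diffeomorphism $j$ from a neighbourhood of $W$ to one of $W^0$ which respects the blocks, is a contactomorphism near the rims, and matches the dividing sets on the sides. To construct it, map first the side of~$T$, then those of the joints, and extend over gates and blocks. By Lemma~\ref{lem:blocks}(b), we can change the contact structure on $S^3$ by a diffeomorphism so that $j$ becomes a contact embedding near~$W$. The new structure is adapted to $H^0$ with the same dividing sets. By (C4), the three solid tori are still sharp.

Regard $B$ as the complement of a point $\infty$ in a second copy of the standard~$S^3$. The complements of $W$ and $W^0$ are tight balls, so by (C3) the map $j$ extends to a contactomorphism of the two spheres. After a contact isotopy supported outside~$W$, we have $j(\infty)\notin H^0$. Set $H=j^{-1}(H^0)$.
\end{proof}

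\section{Proof of the stability theorem}
\label{section:stability}

We now prove Proposition~\ref{prop:stability}. Put $\eta=\eps/20$, and apply Lemma~\ref{lem:exist} to the cover by Darboux balls of diameter $<\eta$.

For each tube $T$ of~$N$, choose a scaffold $H_T$ as in Lemma~\ref{lem:theta} inside one of these balls. Its two auxiliary tubes are allowed to meet other parts of~$N$. In each of the three solid tori of $H_T$, choose a Legendrian core $c$ with $\tb=-1$. By general position, these cores can be taken disjoint from all rims of~$N$. The family $\VV$ consists of
\begin{itemize}
\item pairwise disjoint thin tubular neighbourhoods $V_\alpha$ of the rims $\alpha$ of~$N$;
\item thin tubular neighbourhoods $V_c$ of the cores~$c$, relatively compact in the interiors of their solid tori and disjoint from all the~$V_\alpha$.
\end{itemize}
This is a locally finite family of sharp solid tori of diameter $<\eta$.

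Let $\xi'$ be as in the proposition. By a \emph{move} we mean replacing $\xi'$ with its pull-back under a diffeomorphism supported in a locally finite disjoint union of open sets of diameter $<\eta$. The result is again called~$\xi'$. We shall reach $\xi$ in eight moves. Throughout, $\xi'$ therefore remains tight on open sets of diameter $<\eps-16\eta=4\eta$.

\subsection*{Fixing the rims}
Each $V_\alpha$ has a $\xi'$-Legendrian core with $\tb=-1$. As a framed knot in $V_\alpha$, it is isotopic to~$\alpha$. By the neighbourhood theorem for Legendrian knots, a first move, supported in the~$V_\alpha$, gives $\xi'=\xi$ near all rims. A second, $C^\infty$-small move makes the sides and gates convex, so that $\xi'$ is adapted to~$N$. If this move is small enough, the $V_c$ are still sharp for~$\xi'$.

\subsection*{Untwisting the joints}
In standard coordinates near a rim~$\alpha$, consider
\[ (\theta,x,y)\longmapsto\bigl(\theta+\pi b(x^2+y^2),x,y\bigr), \]
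where $b$ is a bump function equal to $1$ near~$0$, chosen so that the map is supported in~$V_\alpha$. It preserves the sides and gates, and it preserves $\xi$ near~$\alpha$. On each of the two adjacent sides it acts as half a Dehn twist along the boundary.

On a pair of pants, two arc systems as in Lemma~\ref{lem:blocks}(a) differ, up to isotopy rel boundary, by such half twists. Each rim belongs to exactly one joint. So after a third move, made up of powers of these maps, the dividing sets of $\xi$ and $\xi'$ are isotopic rel boundary on the side of every joint.

\subsection*{The twisting of the tubes}
On the side of a tube~$T$, the dividing set of $\xi'$ is now obtained from that of $\xi$ by some number $n\in\frac12\Z$ of Dehn twists. We claim that $n=0$.

For the purpose of this argument only, perturb $\xi'$ so that the sides of the auxiliary tubes $T',T''$ of $H_T$ are convex as well. This defines twisting numbers $n',n''$ in the same way. Consider the solid torus in $H_T$ that contains $T$ and~$T'$. For~$\xi$, its dividing curves are longitudes of framing~$-1$. For~$\xi'$, they are therefore longitudes of framing $-1+\sigma(n+n')$, where the sign $\sigma=\pm1$ depends only on orientation conventions. The interior of this solid torus is sharp for~$\xi'$, because the corresponding $V_c$ is. By (C4) we get $n+n'=0$. The other two solid tori give
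\[ n+n''=0,\qquad n'+n''=0, \]
and the three equations together imply $n=0$.

\subsection*{Fixing the cells}
By Lemma~\ref{lem:blocks}(b), three more moves give $\xi'=\xi$ near~$N$. Next consider the discs $F$ of Lemma~\ref{lem:exist}. Choose disjoint neighbourhoods of their interiors that miss the rest of the $2$-skeleton. By (C1) and (C2), a seventh move, supported in these neighbourhoods, gives $\xi'=\xi$ near the whole $2$-skeleton. By (C3), an eighth move, supported in the $3$-cells, gives $\xi'=\xi$ everywhere.

The composition $h$ of the eight diffeomorphisms satisfies $\|h\|\leq8\eta<\eps$. In each move, we do nothing on account of a rim, side, gate, block or cell near which the two structures already agree. Each move is then supported within distance $2\eta$ of the set where they currently differ. So $h$ is supported within distance $16\eta<\eps$ of the set where they differed initially. This proves Proposition~\ref{prop:stability}.\qed

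\section{From a homeomorphism to a contactomorphism}
\label{section:approx}

We need two results from topology.

\begin{itemize}
\item[(T1)] Let $C$ be a compact subset of an open set $U\subset M$. For every $\eps>0$ there is a $\delta>0$ such that each topological embedding $\phi\co U\to M$ with $\|\phi\|<\delta$ agrees on $C$ with a homeomorphism $\psi$ of~$M$, compactly supported in~$U$, with $\|\psi\|<\eps$. This follows from Edwards--Kirby \cite[Thm.~5.1]{edki71}.
\item[(T2)] A homeomorphism between smooth $3$-manifolds can be approximated by diffeomorphisms, within any positive continuous error function. If it is a local diffeomorphism near a closed set, it need not be changed on that set. See \cite{mois52,bing54,munk60}.
\end{itemize}

By (T1), if $K$ is a core of an open solid torus~$V$, then every embedding sufficiently close to the inclusion on a given neighbourhood of $K$ maps $K$ to a core of~$V$.

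\begin{lem}
\label{lem:correct}
Suppose that $f\co M\to M'$ satisfies condition {\rm (b)} of Theorem~\ref{thm:approx}. Given a complete Riemannian metric on $M$ and a number $\eps>0$, there is a continuous function $\delta\co M\to\R^+$ with the following property. For every diffeomorphism $g\co M\to M'$ with $d(x,g^{-1}f(x))<\delta(x)$, there is a diffeomorphism $h$ of $M$ such that $gh$ is a contactomorphism, $\|h\|<\eps$, and $h(x)=x$ whenever $g$ is a contact embedding on the $\eps$-ball about~$x$.
\end{lem}

\begin{proof}
Enlarging the metric strengthens the conclusion. So we may assume that each set of diameter $\leq3\eps$ lies in one of the neighbourhoods in~(b) and is mapped by $f$ into a Darboux ball. Let $\VV$ be given by Proposition~\ref{prop:stability}. For $V\in\VV$, choose a Legendrian core $K_V$ of $f(V)$ with $\tb=-1$.

Since $\VV$ is locally finite, we can choose $\delta<\eps$ so small that $g^{-1}f$ preserves the orientation and maps each core $f^{-1}(K_V)$ to a core of~$V$. Then $g^{-1}(K_V)$ shows that $V$ is sharp for $g^*\xi'$. If $S$ has diameter $<\eps$, then $f^{-1}g(S)$ has diameter $\leq3\eps$, so $g(S)$ lies in a Darboux ball. Hence Proposition~\ref{prop:stability} applies to $g^*\xi'$.
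\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Clearly (c) implies~(a).

Assume (a), and let $U$ be an open ball on which $f$ is a uniform limit of contact embeddings~$g_i$. Then $f$ preserves the orientation. Let $V\subset U$ be a solid torus whose core $L$ is a Legendrian unknot with $\tb=-1$. The knot $L$ is also unknotted in the ball~$U$, so $g_i(L)$ is a Legendrian unknot with $\tb=-1$. For large~$i$, the curve $f^{-1}g_i(L)$ is a core of~$V$. So $g_i(L)$ is a core of $f(V)$, which proves~(b).

Assume (b). Choose the metric on $M$ so large that $d(x,y)<2$ implies $d(f(x),f(y))<\eps(x)$. Apply Lemma~\ref{lem:correct} with the constant~$1$ and with $\delta<1$, taking $g$ from~(T2). Then $\|f^{-1}gh\|\leq2$, with strict inequality at each point, so $gh$ is a contactomorphism as in~(c).
\end{proof}

The relative part of Lemma~\ref{lem:correct} yields a contact version of~(T1).

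\begin{prop}
\label{prop:extension}
Let $C$ be a compact subset of an open set $U\subset(M,\xi)$. For every $\eps>0$ there is a $\delta>0$ such that each contact embedding $\phi\co U\to M$ with $\|\phi\|<\delta$ agrees near $C$ with a contactomorphism $\psi$ of~$M$, compactly supported in~$U$, with $\|\psi\|<\eps$.
\end{prop}

\begin{proof}
We may assume $C_{4\eps}\subset U$. By (T1) and (T2), there is a diffeomorphism $g$ of $M$ that equals $\phi$ on $C_{2\eps}$ and the identity outside~$C_{3\eps}$, and $\|g\|$ is as small as we please if $\delta$ is small enough. Apply Lemma~\ref{lem:correct} with $f=\id$ and the constant $\eps/2$. The resulting $h$ is the identity on $C_\eps$ and outside $C_{7\eps/2}$. Set $\psi=gh$.
\end{proof}

\begin{rem}
A compactly supported contactomorphism of a Darboux ball preserves the coorientation. By the proposition, so does every contact embedding that is $C^0$-close to the inclusion. Hence our results also hold if contact structures are cooriented and contact embeddings are required to preserve coorientations.
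\end{rem}

\section{Smoothing a topological contact manifold}
\label{section:smoothing}

We shall smooth one chart at a time. The following lemma ensures that the modified chart is compatible with the given atlas along the frontier of the overlap.

\begin{lem}
\label{lem:frontier}
Let $Z$ be a relatively compact open subset of $(M,\xi)$ without compact components. There is a continuous function $\delta\co Z\to\R^+$ such that every contact homeomorphism $k$ of $Z$ with $d(x,k(x))<\delta(x)$ extends by the identity to a contact homeomorphism $\bar k$ of~$M$.
\end{lem}

\begin{proof}
Exhaust $Z$ by compact $3$-dimensional submanifolds $C_j\subset\Int C_{j+1}$. Choose neighbourhoods $U_j$ of $\partial C_j$ that are relatively compact and locally finite in~$Z$. We require $\delta(x)<\frac12d(x,M\setminus Z)$, so that $\bar k$ is a homeomorphism. On $U_j$, we also require $\delta$ to be smaller than the constant provided by Proposition~\ref{prop:extension} for $\partial C_j\subset U_j$ and $\eps=1/j$.

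By Theorem~\ref{thm:approx}, the map $k$ is a uniform limit of contactomorphisms of $Z$ that satisfy the same bound. So we may assume that $k$ is a contactomorphism. Let $\psi_j$ be a contactomorphism of $M$ with $\|\psi_j\|<1/j$ that agrees with $k$ near~$\partial C_j$. Then $\psi_j^{-1}\bar k$ is the identity near $\partial C_j$, and hence preserves~$C_j$. Define $k_j$ to be $\psi_j^{-1}k$ on $C_j$ and the identity elsewhere. This is a contactomorphism of~$M$. Its distance from $\bar k$ is at most $1/j$ on~$C_j$, and at most $\sup_{Z\setminus C_j}\delta$ elsewhere. So $k_j\to\bar k$ uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
Uniqueness follows from Theorem~\ref{thm:approx}. For existence, cover the manifold by countably many charts with bounded images. Suppose that the union $O$ of the first $m$ chart domains carries a smooth contact structure compatible with the given atlas. Identify the next chart domain $U$ with its image in $(\R^3,\xist)$.

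The set $Z=O\cap U$ is a smooth contact manifold in two ways, which we denote by $Z_U$ and~$Z_O$. The identity $Z_U\to Z_O$ is a contact homeomorphism. By Theorem~\ref{thm:approx}, there is a contactomorphism $k\co Z_U\to Z_O$ that approximates it within the function $\delta$ of Lemma~\ref{lem:frontier}. As a self-map of $Z_U$, the map $k$ is a contact homeomorphism, so it extends to a contact homeomorphism $\bar k$ of~$\R^3$. The chart $\bar k^{-1}$ on $U$ is compatible with the given atlas, and it restricts to a contact embedding of~$Z_O$. Thus the smooth contact structure extends to $O\cup U$ without change on~$O$. Induction on $m$ completes the proof.
\end{proof}

\section{On the topology of the group of contact homeomorphisms}
\label{section:group}

In this section $M$ is closed, and we may take it to be connected. A \emph{family} is a $C^\infty$-continuous map from a compact polyhedron. We use two further facts.

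\begin{itemize}
\item[(C5)] The group of compactly supported contactomorphisms of $(\R^3,\xist)$ is weakly contractible. This is the theorem of Eliashberg--Mishachev~\cite{elmi21}, combined with~\cite{hatc83}.
\item[(C6)] Let $\phi_k\co U\to M$ be a family of contact embeddings, and suppose that $\phi_{k_0}$ agrees near a compact set $C\subset U$ with $\psi\in\Cont(M,\xi)$. Then, for $k$ near~$k_0$, there is a family $\psi_k\in\Cont(M,\xi)$ with $\psi_{k_0}=\psi$ and $\psi_k=\phi_k$ on~$C$. Indeed, $\psi^{-1}\phi_k$ is $C^\infty$-close to the inclusion near~$C$, so it has a small generating function~\cite{lych77}, which can be cut off.
\end{itemize}

For a compact set $Z\subset M$, put
\[ \CC(Z,\eps)=\{\phi\in\Cont(M,\xi)\co\ \|\phi\|<\eps,\ \phi=\id\text{ outside }Z_\eps\}. \]
Call $Z$ \emph{good} if, for all $n$ and $\eps>0$, there is a $\delta>0$ such that every family in $\CC(Z,\delta)$ of dimension $\leq n$ is homotopic in $\CC(Z,\eps)$ to the constant family~$\id$. We want to show that $M$ is good. The next lemma is proved by a selection argument in the manner of Michael~\cite{mich56}.

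\begin{lem}
\label{lem:fragment}
Let $A,B\subset M$ be non-empty compact sets such that $A\cap B$ is good. For all $n$ and $\eps>0$ there is a $\delta>0$ such that every family $\phi_k$ in $\CC(A\cup B,\delta)$ of dimension $\leq n$ factors as $\phi_k=\psi_k\chi_k$, with families $\psi_k$ in $\CC(A,\eps)$ and $\chi_k$ in $\CC(B,\eps)$.
\end{lem}

\begin{proof}
Put $Y=A\cap B$ and
\[ M^A=\{x\co d(x,A)\leq d(x,B)\},\qquad M^B=\{x\co d(x,B)\leq d(x,A)\}. \]
Call a contactomorphism $\psi$ a \emph{$\rho$-cut} of $\phi$ if
\[ \|\psi\|<\rho,\qquad \psi=\phi\ \text{ on } M^A\setminus Y_\rho,\qquad \psi=\id\ \text{ on } M^B\setminus Y_\rho. \]
If $\delta<\eps/2$ and $\psi$ is an $\eps/2$-cut of $\phi\in\CC(A\cup B,\delta)$, then $\psi\in\CC(A,\eps)$ and $\psi^{-1}\phi\in\CC(B,\eps)$. So it suffices to find a family of $\eps/2$-cuts.

We first show that, given $\rho>0$, each single $\phi\in\CC(A\cup B,\delta)$ has a $\rho$-cut if $\delta$ is small. The compact set $E=(M^A\cap M^B)\setminus Y_{\rho/4}$ is disjoint from $A\cup B$. Take $\delta<\rho/4$ with $2\delta<d(E,A\cup B)$, so that $\phi=\id$ on~$E_\delta$. On $U=M\setminus\overline{Y_{\rho/2}}$, define $\tilde\phi$ to be $\phi$ on $M^A$ and the identity on~$M^B$. This is a local contactomorphism. It is also injective: if $x\in U\cap M^A$ and $\phi(x)\in M^B$, then a shortest path from $x$ to $\phi(x)$ meets~$E$, and so $\phi(x)=x$. For small~$\delta$, Proposition~\ref{prop:extension} with $C=M\setminus Y_\rho$ turns $\tilde\phi$ into a $\rho$-cut. By (C6), such cuts can be chosen continuously near any given parameter value.

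Now put $\rho_n=\eps/2$. Since $Y$ is good, we can successively choose $\rho_j<\rho_{j+1}/2$, for $j=n-1,\dots,0$, such that every $j$-sphere in $\CC(Y,2\rho_j)$ is null-homotopic in $\CC(Y,\rho_{j+1}/2)$. Choose $\delta$ so that $\rho_0$-cuts exist. Subdivide the parameter space so that over each closed simplex $\sigma$ there is a family $\psi^\sigma_k$ of $\rho_0$-cuts.

Suppose we have a family $\psi_k$ of $\rho_j$-cuts over the $j$-skeleton, and let $\sigma$ be a $(j+1)$-simplex. For $k\in\partial\sigma$, the maps $\psi_k$ and $\psi_k^\sigma$ agree outside~$Y_{\rho_j}$. Hence
\[ \gamma_k=(\psi_k^\sigma)^{-1}\psi_k\in\CC(Y,2\rho_j). \]
Extend $\gamma_k$ over $\sigma$ in $\CC(Y,\rho_{j+1}/2)$. Then $\psi_k^\sigma\gamma_k$ is a family of $\rho_{j+1}$-cuts that extends $\psi_k$ over~$\sigma$. After $n$ steps we have the required family.
\end{proof}

\begin{prop}
\label{prop:good}
Every subpolyhedron $Z$ of a smooth triangulation of $M$ is good. In particular, $M$ is good.
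\end{prop}

\begin{proof}
We argue by induction on $\dim Z$, starting from the empty set. Given $n$ and~$\eps$, subdivide $Z$ so finely that each of its maximal simplices $A_1,\dots,A_r$ lies in a Darboux ball $B_i$ of diameter $<\eps/2$. Choose $\eta<\eps/(2r)$ such that the closure of $(A_i)_\eta$ lies in~$B_i$.

The sets $A_i\cap(A_{i+1}\cup\dots\cup A_r)$ have smaller dimension than~$Z$, so they are good. Applying Lemma~\ref{lem:fragment} $r-1$ times, we find a $\delta$ such that each family in $\CC(Z,\delta)$ of dimension $\leq n$ is a product of $r$ families, the $i$-th lying in $\CC(A_i,\eta)$. By (C5), the $i$-th factor can be contracted through contactomorphisms supported in~$B_i$. Contract the factors one after the other. During this homotopy the product is the identity outside~$Z_\eps$, and it moves points by at most $\eps/2+r\eta<\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
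By the case $n=0$ of Proposition~\ref{prop:good}, every $C^0$-small contactomorphism lies in $\Cont_0(M,\xi)$. So this subgroup is $C^0$-open, and hence $C^0$-closed.

For the weak equivalence we follow a classical argument of Eilenberg and Wilder~\cite{eiwi42}. Let $F\co D^n\to\Homeo(M,\xi)$ be a continuous map whose restriction to $\partial D^n$ is a family in $\Cont(M,\xi)$. We have to deform~$F$, rel boundary, into such a family.

Triangulate $D^n\times(0,1]$ with mesh tending to zero towards $D^n\times\{0\}$. Set $G(k,t)=F(k)$ on $\partial D^n\times(0,1]$. At each remaining vertex $(k,t)$, let $G(k,t)$ be a contactomorphism within distance $t$ of $F(k)$, which exists by Theorem~\ref{thm:approx}. The uniform distance is invariant under right multiplication. So by Proposition~\ref{prop:good}, spheres in $\Cont(M,\xi)$ of dimension $\leq n$ and of small diameter bound discs of small diameter, uniformly over the group. We can therefore extend~$G$, skeleton by skeleton, to a $C^\infty$-continuous map on $D^n\times(0,t_0]$ for some $t_0>0$, in such a way that the diameters of the images of the simplices tend to zero with~$t$. Setting $G(k,0)=F(k)$ gives a homotopy in $\Homeo(M,\xi)$, rel boundary, from $F$ to the family $G(\cdot,t_0)$.
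\end{proof}

\begin{rem}
Every computation of homotopy groups of $\Cont(M,\xi)$ now applies to $\Homeo(M,\xi)$. For example, the contactomorphism $\rc$ of $(S^1\times S^2,\xist)$ in~\cite{dige10} has infinite order in $\pi_0\Homeo(S^1\times S^2,\xist)$. Its square is isotopic to the identity as a homeomorphism, and the rotation numbers that detect its powers are defined in terms of derivatives.
\end{rem}

\section{Singularities, Legendrian knots and simplicity}
\label{section:appl}

Condition (b) of Theorem~\ref{thm:approx} can be checked in situations where no approximating maps are given. In the first application, the singular set may be a wild knot or a wild Cantor set.

\begin{cor}
Let $f\co M\to M'$ be a homeomorphism between contact $3$-manifolds. Suppose that $f$ is a contact embedding outside a closed set $S$ of vanishing $2$-dimensional Hausdorff measure with respect to a Riemannian metric. Then $f$ can be approximated by contactomorphisms. In particular, $M$ and $M'$ are contactomorphic.
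\end{cor}

\begin{proof}
The map $f$ preserves the orientation, since $M\setminus S$ is dense. Let $V$ be a sharp solid torus in a Darboux ball, with Legendrian core~$L$ of $\tb=-1$. Identify the ball with the Heisenberg group, so that left translations are contactomorphisms. The translate $aL$ meets $S$ only if $a\in S\cdot L^{-1}$, and this set has Lebesgue measure zero. So we may assume that $L$ misses~$S$. Then $f(L)$ is a Legendrian core of $f(V)$. It is an unknot with $\tb=-1$, because $f$ preserves linking numbers. Hence (b) holds.
\end{proof}

\begin{cor}
Let $L,L'$ be Legendrian knots in a closed contact $3$-manifold. If there is a path $f_t$ in $\Homeo(M,\xi)$ with $f_0=\id$ and $f_1(L)=L'$, then $L$ and $L'$ are Legendrian isotopic.
\end{cor}

\begin{proof}
Subdivide the path finely, and approximate it by contactomorphisms at the points of subdivision. Since $\Cont_0(M,\xi)$ is $C^0$-open, this shows that $f_1$ is approximated by elements $g\in\Cont_0(M,\xi)$.

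Choose standard open neighbourhoods $V$ of $L$ and $V'$ of $L'$ with $f_1(\overline V)\subset V'$. For $g$ close to~$f_1$, the knot $g(L)$ is a core of~$V'$, and $L'$ is a core of $g(V)\subset V'$. By (C4), applied to both solid tori, $g(L)$ and $L'$ have the same contact framing. A Legendrian core of $V'\cong J^1(S^1)$ with maximal framing is Legendrian isotopic to the zero section, by the classification in~\cite{dige07}. So $g(L)$ is Legendrian isotopic to~$L'$.
\end{proof}

In particular, the Legendrian knots $L_k$ in $S^1\times S^2\#S^1\times S^2$ that are distinguished in~\cite{dige10} remain distinct under isotopies through contact homeomorphisms.

Our last application contrasts with the area-preserving case in dimension two, where the corresponding group for the disc is not simple~\cite{chs24}.

\begin{cor}
For a closed connected contact $3$-manifold, the path component $G$ of the identity in $\Homeo(M,\xi)$ is a simple group.
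\end{cor}

\begin{proof}
We first observe that Proposition~\ref{prop:extension} remains true with contact homeomorphisms in place of smooth maps. Choose a compact $3$-dimensional submanifold $C'\subset U$ containing $C$ in its interior, and a collar neighbourhood $Z$ of $\partial C'$ with compact closure in $U\setminus C$. By Theorem~\ref{thm:approx} and Lemma~\ref{lem:frontier}, a small change of $\phi$ on $Z$ makes it a smooth contact embedding there. Proposition~\ref{prop:extension} gives a small contactomorphism $\psi$ supported in $Z$ that agrees with $\phi$ near~$\partial C'$. The map that equals $\psi^{-1}\phi$ on $C'$ and the identity elsewhere is the required extension.

The construction of a single cut in Lemma~\ref{lem:fragment} therefore applies to contact homeomorphisms. As in Proposition~\ref{prop:good}, every element of $G$ near the identity is thus a product of contact homeomorphisms with compact support in Darboux balls. Such maps lie in~$G$, as one sees by conjugating with contact dilations. So they generate~$G$.

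The rest is Anderson's argument~\cite{ande58}. Let $g\neq\id$ lie in a normal subgroup $K$ of~$G$, and choose a Darboux ball $B$ with $g(B)\cap B=\emptyset$. Choose a contactomorphism $t$ with compact support in $B$, and a ball $B_0\subset B$, such that the balls $t^i(B_0)$, $i\geq0$, are disjoint and shrink to a point. Each of our generators is conjugate in $G$ to a map $a$ supported in~$B_0$. The infinite product $b=\prod_{i\geq0}t^iat^{-i}$ converges uniformly to a contact homeomorphism with compact support in~$B$, and
\[ a=[b,t]=[[b,g],t]\in K. \]
Hence $K=G$.
\end{proof}

\end{document}
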